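\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\numberwithin{equation}{thm}
\def\ann{\operatorname{ann}}
\def\db{\operatorname{\mathsf{D^b}}}
\def\ds{\operatorname{\mathsf{D_{sg}}}}
\def\E{\mathsf{E}}
\def\hE{\widehat{\mathsf{E}}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\ge{\geqslant}
\def\Hom{\operatorname{Hom}}
\def\le{\leqslant}
\def\m{\mathfrak{m}}
\def\mod{\operatorname{\mathsf{mod}}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\sing{\operatorname{Sing}}
\def\spec{\operatorname{Spec}}
\def\supp{\operatorname{Supp}}
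\def\syz{\Omega}
\def\T{\mathcal{T}}
\def\thick{\operatorname{\mathsf{thick}}}
\def\Tor{\operatorname{Tor}}
\def\V{\mathrm{V}}
\def\W{\mathsf{W}}
\def\ZZ{\mathbb{Z}}
\begin{document}
\title{Singularity categories of commutative rings determine singular loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a triangle equivalence between the singularity categories of two commutative noetherian rings induces an order isomorphism between their singular loci. It is a homeomorphism when one of the loci is closed, for instance when one of the rings is excellent, and an example shows that closedness cannot be omitted. This settles a question of Matsui. Away from characteristic two, the equivalence also preserves the residue fields at singular points and the seminormalization of a closed singular locus. The proofs rest on the fact, established here, that the center of the singularity category of a singular local ring is a local ring.
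\end{abstract}
\maketitle

\section{Introduction}
The singularity category $\ds(R)$ of a noetherian ring $R$ is the Verdier quotient of the bounded derived category by the perfect complexes.
It goes back to Buchweitz \cite{Buc}, who used it to study Tate cohomology and maximal Cohen--Macaulay modules, and to Orlov \cite{Orl}, who related it to mirror symmetry.
Two rings are called \emph{singularly equivalent} if their singularity categories are triangle equivalent.
Such rings can be quite different, even if they are commutative.
Kn\"orrer periodicity \cite{Kno} changes the Krull dimension, and an equivalence found by Kalck \cite{Kal1} changes its parity.

Let $R$ and $S$ be commutative noetherian rings, and write $\sing R$ for the set of primes $\p$ such that $R_\p$ is not regular.
Matsui \cite[Question 1.1]{M2019} asked whether $\sing R$ and $\sing S$ must be homeomorphic if $R$ and $S$ are singularly equivalent.
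He gave the following partial answer.

\begin{thm}[Matsui]\label{int_matsui}
Let $R$ and $S$ be local rings that are locally hypersurfaces on their punctured spectra.
Suppose that they are Gorenstein, or that they are Cohen--Macaulay with quasi-decomposable maximal ideals.
If $R$ and $S$ are singularly equivalent, then $\sing R$ and $\sing S$ are homeomorphic.
\end{thm}
\noindent
The hypotheses give control of the thick subcategories of $\ds(R)$, and the same approach covers rings that are locally hypersurfaces \cite{M2021}.
Several further results are known for Gorenstein rings.
Liu and Zeng \cite{LZ} showed that the dg singularity category of a finitely generated Gorenstein algebra determines the dimension of the singular locus.
Chen and Zeng \cite{CZ} recovered the reduced singular locus of a Gorenstein abelian quotient singularity.
Puthenpurakal \cite{Put} proved that the residue fields of singularly equivalent singular Gorenstein local rings have the same characteristic, and that if one is algebraically closed, then the other is isomorphic to it or real closed.

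Our first theorem answers Matsui's question with no hypothesis on the type of the singularities.

\begin{thm}[Corollary \ref{mainthm} and Example \ref{ex_hochster}]\label{int_thm1}
Let $R$ and $S$ be singularly equivalent commutative noetherian rings.
\begin{enumerate}[\rm(1)]
\item
There is an isomorphism of partially ordered sets $\phi:\sing R\to\sing S$.
\item
If $\sing R$ is closed in $\spec R$, then $\sing S$ is closed in $\spec S$ and $\phi$ is a homeomorphism.
\end{enumerate}
If $\sing R$ is not closed, then $\sing R$ and $\sing S$ need not be homeomorphic.
\end{thm}
\noindent
In particular, the answer is affirmative as soon as one of the two rings is excellent.

Matsui \cite[Section 1]{M2019} also raised the problem of recovering the scheme structure of the singular locus.
We recover it up to seminormalization, and we compare the local rings at corresponding points.

\begin{thm}[Theorems \ref{thm_scheme} and \ref{thm_loci}]\label{int_thm2}
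The map $\phi$ of Theorem \ref{int_thm1} has the following properties.
\begin{enumerate}[\rm(1)]
\item
The residue fields at $\p$ and $\phi(\p)$ are isomorphic, except possibly when they are imperfect of characteristic two.
\item
If $2$ is a unit of $R$ and $\sing R$ is closed, then the reduced schemes $\sing R$ and $\sing S$ have isomorphic seminormalizations.
\item
The local rings $R_\p$ and $S_{\phi(\p)}$ are singularly equivalent.
If one of them is Gorenstein, a complete intersection of codimension $c$, or dominant, then so is the other.
\end{enumerate}
\end{thm}

We use neither a dg enhancement nor a classification of thick subcategories.
Instead we locate $\sing R$ in the spectrum of the center of $\ds(R)$.
The idea of comparing the singular locus with a ring of central operators appears in \cite{LZ}, where Tate--Hochschild cohomology plays this role.
For the triangulated center, everything depends on the local statement below.

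\begin{thm}[Theorem \ref{thm_local} and Proposition \ref{prop_degree}]\label{int_thm3}
Let $R$ be a singular local ring with residue field $k$.
Then the center of $\ds(R)$ is a local ring.
Its residue field is a purely inseparable extension of $k$ whose degree is a power of two.
\end{thm}
\noindent
The method comes from the key lemma of Mifune and Tanigawa \cite[Lemma 2.3]{MT}.
It states that if $0\to Y\to X\to k\to0$ is exact and $\Ext_R^{\gg0}(A,Y)=0=\Ext_R^{\gg0}(X,B)$, then $A$ has finite projective dimension or $B$ has finite injective dimension.
Thus $k$ cannot be divided nontrivially between two orthogonal classes.
Their proof uses the fact that the differentials of a minimal free resolution vanish on $k$.
This breaks long exact sequences into a chain of surjections, whose kernels are sums of copies of an Ext module counted by Betti numbers, and the chain stabilizes.
Their lemma does not apply directly to $\ds(R)$ when $R$ is not Gorenstein, since orthogonality there need not force Ext to vanish.
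In Lemma \ref{keylem} we build such a chain out of modules over $\Ext_R^*(k,k)$, and use degreewise stabilization and torsionfreeness where they use the noetherian property.

Section 2 contains this lemma and the proof of Theorem \ref{int_thm1}.
Residue fields and scheme structures are treated in Section 3, and the local rings at corresponding singular points in Section 4.

\begin{conv}
The letters $R$ and $S$ denote commutative noetherian rings, and $\kappa(\p)$ is the residue field at a prime $\p$.
When $R$ is local, $\m$ and $k$ are its maximal ideal and residue field, and syzygies are taken in minimal free resolutions.
We regard $\db(R)$ as the full subcategory of the derived category $\mathsf{D}(R)$ formed by the complexes with finitely generated total homology.
Triangle equivalences are not assumed to be linear over any base ring.
\end{conv}

\section{Proof of the main theorem}
This section identifies $\sing R$ with a set of primes of the center of $\ds(R)$.
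We first fix notation and collect the standard facts that we need.

\begin{dfn}\label{def_center}
Let $\T$ be an essentially small triangulated category.
\begin{enumerate}[\rm(1)]
\item
The \emph{center} $Z=Z(\T)$ is the commutative ring of natural endomorphisms $z$ of the identity functor such that $z_{M[1]}=z_M[1]$ for all $M\in\T$.
\item
For $M\in\T$ put $\ann_ZM=\{z\in Z\mid z_M=0\}$, and set
\[
\W(\T)=\bigcup_{M\in\T}\V(\ann_ZM)\subseteq\spec Z.
\]
We write $\thick M$ for the smallest thick subcategory containing $M$.
\item
Let $\T=\ds(R)$, so that $Z$ is an $R$-algebra.
We denote by $\ann_RM$ the preimage of $\ann_ZM$ in $R$, and by $\supp M$ the set of primes $\p$ such that $M_\p\ne0$ in $\ds(R_\p)$.
\item
Let $R$ be local.
For $M\in\mathsf{D}(R)$ and $N\in\db(R)$ we set
\[
\E(M)=\bigoplus_{i\in\ZZ}\Hom_{\mathsf{D}(R)}(M,k[i]),\qquad
\hE(N)=\bigoplus_{i\in\ZZ}\Hom_{\ds(R)}(N,k[i]).
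\]
Composition makes $E=E_R=\E(k)$ and $\widehat E=\widehat E_R=\hE(k)$ graded $k$-algebras.
It makes $\E(M)$ a graded left $E$-module and $\hE(N)$ a graded left $\widehat E$-module.
The natural map $\E(N)\to\hE(N)$ is $E$-linear.
\end{enumerate}
\end{dfn}

\begin{rem}\label{rmk_basic}
Put $Z=Z(\ds(R))$.
\begin{enumerate}[\rm(1)]
\item
Every object of $\ds(R)$ is isomorphic to a shift of a finitely generated module.
For such modules $M$ and $N$, the isomorphisms $M\cong(\syz^nM)[n]$ and $N\cong(\syz^nN)[n]$ induce an isomorphism
\[
\varinjlim_n\underline{\Hom}_R(\syz^nM,\syz^nN)\xrightarrow{\ \cong\ }\Hom_{\ds(R)}(M,N)
\]
compatible with composition; see \cite{KV} or \cite[Corollary 3.9]{Bel}.
Here $\underline{\Hom}$ denotes homomorphisms modulo those factoring through projective modules.
\item
By (1), the endomorphism ring of an object of $\ds(R)$ is a direct limit of module-finite $R$-algebras.
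Hence each of its elements is integral over $R$.
\item
Let $R\to R'$ be a flat homomorphism of noetherian rings.
Since $\underline{\Hom}$ commutes with flat base change, (1) gives $\Hom_{\ds(R)}(M,N)\otimes_RR'\cong\Hom_{\ds(R')}(M\otimes_RR',N\otimes_RR')$ for all $M,N\in\ds(R)$.
\item
Applying (3) to $R\to R_\p$ and the identity of $M$, we get $\supp M=\V(\ann_RM)$.
If $\p\in\sing R$, then $\supp R/\p=\V(\p)$.
So $\sing R$ is the union of all supports, and it is closed if and only if it is the support of a single object.
\item
The functor $\ds(R)\to\ds(R_\p)$ is essentially surjective, and by (3) each morphism $M_\p\to N_\p$ has the form $f/s$ with $f:M\to N$ and $s\notin\p$.
Therefore each $z\in Z$ induces an element of $Z(\ds(R_\p))$ whose value at $M_\p$ is $(z_M)_\p$.
\item
Let $z\in Z$, and let $L\to M\to N\to L[1]$ be an exact triangle.
If $z_L$ and $z_N$ are invertible, then so is $z_M$.
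If $z_L^a=0$ and $z_N^b=0$, then $z_M^{a+b}=0$.
Thus the objects on which $z$ is invertible form a thick subcategory, and so do those on which $z$ is nilpotent.
\item
Let $R$ be a singular local ring.
Then $E$ is the universal enveloping algebra of the homotopy Lie algebra $\pi$ of $R$, and $\pi^2\ne0$; see \cite[Section 7.1 and Theorem 10.2.1]{Avr}.
The associated graded algebra of the Poincar\'e--Birkhoff--Witt filtration is $\operatorname{Sym}(\pi^{\mathrm{even}})\otimes_k\bigwedge(\pi^{\mathrm{odd}})$.
Hence every nonzero element of $\pi^2$ is a non-zerodivisor of $E$ on both sides.
We fix such an element $\chi=\chi_R\in E^2$, and call an $E$-module \emph{torsionfree} if $\chi$ acts injectively on it.
\end{enumerate}
\end{rem}

The next lemma compares $E$ with $\widehat E$.
The injectivity of $E\to\widehat E$ is a theorem of Martsinkovsky \cite{Mar}; see also \cite{AV}.

\begin{lem}\label{lem_torsion}
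Let $R$ be a singular local ring.
\begin{enumerate}[\rm(1)]
\item
If $M\in\db(R)$ and $\E(M)$ is torsionfree, then $\E(M)\to\hE(M)$ is injective.
In particular, $E$ is a subalgebra of $\widehat E$.
\item
For each $c\in\widehat E^0$ we have $E^ic\subseteq E^i$ for all $i\gg0$.
\end{enumerate}
\end{lem}
\begin{proof}
For a perfect complex $P$ we have $\Hom_{\mathsf{D}(R)}(P,k[i])=0$ for $i\gg0$.

(1) A morphism $x:M\to k[i]$ that vanishes in $\ds(R)$ factors through a perfect complex.
Hence $\chi^mx=0$ for $m\gg0$, and so $x=0$.

(2) Write $c=fs^{-1}$, where $f,s:L\to k$ are morphisms in $\db(R)$ and $s$ fits into an exact triangle $P\xrightarrow{p}L\xrightarrow{s}k\to P[1]$ with $P$ perfect.
If $i\gg0$, then $ufp=0$ for every $u\in E^i$.
So $uf=u's$ for some $u'\in E^i$, which means that $uc=u'$.
\end{proof}

We now come to the counterpart of \cite[Lemma 2.3]{MT} for singularity categories.

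\begin{lem}\label{keylem}
Let $R$ be a singular local ring and $n\ge0$.
Suppose that $\syz^nk=X\oplus Y$ as $R$-modules, and that
\[
\Hom_{\ds(R)}(X,Y[i])=0=\Hom_{\ds(R)}(Y,X[i])\quad\text{for all }i\in\ZZ.
\]
Then $X=0$ or $Y=0$.
\end{lem}
\begin{proof}
By minimality, the morphism $k\to(\syz^nk)[n]$ identifies $\E(\syz^nk)$ with the submodule $E^{\ge n}$ of $E$, up to a shift of degrees.
Therefore $\E(X)$ and $\E(Y)$ are torsionfree.

In $\ds(R)$ we have $k\cong X[n]\oplus Y[n]$.
Let $e\in\widehat E^0$ be the projection onto $X[n]$.
Since $e$ factors through $X[n]$ and $1-e$ factors through $Y[n]$, the hypothesis gives
\begin{equation}\label{eq_kill}
e\,\hE(M)=0\ \text{ for }M\in\thick Y,\qquad(1-e)\,\hE(M)=0\ \text{ for }M\in\thick X.
\end{equation}
By Lemma \ref{lem_torsion}(2) there is an integer $m\ge0$ such that $u=\chi^me$ and $v=\chi^m(1-e)$ belong to $E^{2m}$.

Let $P$ and $Q$ be minimal free resolutions of $X$ and $Y$, and let $r_j$ be the rank of $P_j$.
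Put $F=P\otimes_RQ$ and $D=\E(F)$.
We claim that $uD=0$.
Consider the subcomplexes $F(j)=P_{\le j}\otimes_RQ$ of $F$, and put $D_j=\E(F(j))$, so that $D_{-1}=0$.
For each $j\ge0$ there is a degreewise split exact sequence
\[
0\to F(j-1)\to F(j)\to Q[j]^{\oplus r_j}\to0.
\]
It follows by induction that $F(j)$ lies in $\db(R)$ and belongs to $\thick Y$.
All these complexes are minimal complexes of free modules in nonnegative homological degrees, so $\Hom_R(-,k)$ turns them into complexes with zero differential.
We obtain exact sequences of $E$-modules
\begin{equation}\label{eq_chain}
0\to\E(Y[j])^{\oplus r_j}\to D_j\to D_{j-1}\to0\qquad(j\ge0).
\end{equation}
Hence each $D_j$ is torsionfree, and it embeds in $\hE(F(j))$ by Lemma \ref{lem_torsion}(1).
Now \eqref{eq_kill} shows that $uD_j=0$.
The chain of surjections in \eqref{eq_chain} stabilizes in each degree: since $F$ and $F(j)$ agree in degrees at most $j$, the $E$-linear surjection $D\to D_j$ is bijective in those degrees.
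For $x\in D^i$, the element $ux\in D^{i+2m}$ maps to zero in $D_{i+2m}$, and so $ux=0$.
This proves the claim.

The same argument, applied to the subcomplexes $P\otimes_RQ_{\le j}$ of the same complex $F$, shows that $vD=0$.
As $u+v=\chi^m$, we conclude that $\chi^mD=0$.
On the other hand, $D$ surjects onto the torsionfree module $D_0=\E(Y)^{\oplus r_0}$.
Thus $r_0=0$ or $\E(Y)=0$, that is, $X=0$ or $Y=0$.
\end{proof}

\begin{rem}
For Gorenstein $R$, one can deduce directly from \cite[Lemma 2.3]{MT} that $X$ or $Y$ vanishes in $\ds(R)$.
Indeed, $X[n]\to k$ is represented by a surjection $X'\to k$ from a maximal Cohen--Macaulay module, and its kernel $Y'$ is isomorphic to $Y[n-1]$ in $\ds(R)$.
High Ext modules are morphism modules in $\ds(R)$, so $\Ext_R^{\gg0}(X,Y')=0=\Ext_R^{\gg0}(X',Y)$.
One then takes $A=X$ and $B=Y$.
\end{rem}

For a singular local ring $R$, let $C_R$ be the commutative $k$-algebra of those elements of $\widehat E^0$ that commute with every element of $\widehat E$.

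\begin{prop}\label{prop_C}
The ring $C_R$ has exactly one prime ideal, and its residue field $L_R$ is a purely inseparable algebraic extension of $k$.
\end{prop}
\begin{proof}
Let $\overline k$ be an algebraic closure of $k$.
By \cite[Chapter 0, (10.3.1)]{EGA} there is a flat local homomorphism $R\to R'$, where $R'$ is a complete noetherian local ring with maximal ideal $\m R'$ and residue field $\overline k$.
The ring $R'$ is singular, and $\widehat E_{R'}\cong\widehat E_R\otimes_k\overline k$ by Remark \ref{rmk_basic}(3).

Let $e$ be an idempotent of $C_R\otimes_k\overline k$.
It is a central idempotent of $\widehat E_{R'}$ of degree zero.
By Remark \ref{rmk_basic}(1), it comes from an idempotent of $\underline{\End}_{R'}(\syz^n\overline k)$ for some $n$.
As $R'$ is complete, this lifts to an idempotent of $\End_{R'}(\syz^n\overline k)$.
So $\syz^n\overline k=X\oplus Y$, and $e$ is the projection of $\overline k$ onto $X[n]$.
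Since $e$ is central, for all $i$ we have
\[
\Hom_{\ds(R')}(X,Y[i])\cong(1-e)\widehat E_{R'}^i\,e=0,\qquad
\Hom_{\ds(R')}(Y,X[i])\cong e\,\widehat E_{R'}^i(1-e)=0.
\]
Lemma \ref{keylem} shows that $e=0$ or $e=1$.

By Remark \ref{rmk_basic}(2), the nonzero commutative algebra $C_R\otimes_k\overline k$ is the union of its finite-dimensional $\overline k$-subalgebras.
These have no nontrivial idempotents, so each element of $C_R\otimes_k\overline k$ is a unit or is nilpotent.
Hence this algebra has exactly one prime ideal.
The same is then true of $C_R$ and of $L_R\otimes_k\overline k$, and the latter means that the algebraic extension $L_R/k$ is purely inseparable.
\end{proof}

\begin{thm}\label{thm_local}
Let $R$ be a singular local ring.
Then $Z=Z(\ds(R))$ is a local ring with maximal ideal $\{z\in Z\mid z_k\text{ is nilpotent}\}$, and its residue field embeds in $L_R$ over $k$.
\end{thm}
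\begin{proof}
Evaluation at $k$ is an $R$-algebra homomorphism $Z\to C_R$.
The image of $Z$ in $L_R$ is a $k$-subalgebra of an algebraic extension, and so it is a field.
By Proposition \ref{prop_C}, the kernel of $Z\to L_R$ is the ideal in the statement, and $z_k$ is invertible for every $z$ outside it.
It remains to show that such an element $z$ is invertible on every object $M$.

Take an exact triangle $M\xrightarrow{z_M}M\xrightarrow{f}N\xrightarrow{g}M[1]$ in $\ds(R)$.
We have $z_Nf=fz_M=0$ and $gz_N=z_M[1]g=0$.
The first equality shows that $z_N$ factors through $g$, and the second then gives $z_N^2=0$.
Let $K$ be the Koszul complex on a generating set of $\m$.
The complex $K\otimes_RN$ belongs to $\thick N$.
Its homology has finite length, so it also belongs to $\thick k$.
By Remark \ref{rmk_basic}(6), the element $z$ is both nilpotent and invertible on $K\otimes_RN$, which is therefore a perfect complex.
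Now $k\otimes_R^{\mathbf L}N$ is a direct summand of $k\otimes_R^{\mathbf L}(K\otimes_RN)$, so it has bounded homology.
Thus $N$ is perfect, and $z_M$ is an isomorphism.
\end{proof}

Integrality lets us pass from local rings to arbitrary ones.

\begin{thm}\label{thm_global}
Put $Z=Z(\ds(R))$.
Contraction of primes along $R\to Z$ is an isomorphism of partially ordered sets
\[
\gamma_R:\W(\ds(R))\to\sing R,
\]
and it restricts to a homeomorphism $\V(\ann_ZM)\to\supp M$ for every $M\in\ds(R)$.
For $\p\in\sing R$, the residue field of $Z$ at $\gamma_R^{-1}(\p)$ embeds in $L_{R_\p}$ over $\kappa(\p)$.
\end{thm}
\begin{proof}
Fix $M$, and put $A=Z/\ann_ZM\subseteq\End_{\ds(R)}(M)$.
By Remark \ref{rmk_basic}(2), this is an integral extension of $R/\ann_RM$.
So $\V(\ann_ZM)\to\supp M$ is continuous, closed and surjective.

Let $\p\in\supp M$, and let $B$ be the image of $Z(\ds(R_\p))$ in $\End_{\ds(R_\p)}(M_\p)$.
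Since $M_\p\ne0$, Theorem \ref{thm_local} shows that $B$ is local and that its residue field embeds in $L_{R_\p}$.
By Remark \ref{rmk_basic}(3) and (5), the localization $A_\p$ is a subring of $B$.
The ring $B$ is integral over $R_\p$, and hence over $A_\p$.
It follows from lying over that $A_\p$ is local, and that its residue field embeds in that of $B$.
The primes of $A$ over $\p$ correspond to the maximal ideals of $A_\p$, so there is exactly one.
This proves the assertions on homeomorphisms and on residue fields.

The map $\gamma_R$ is surjective by Remark \ref{rmk_basic}(4).
Any two points of $\W(\ds(R))$ lie in a common set $\V(\ann_Z(M\oplus N))$, so it is injective.
It clearly preserves inclusions.
Conversely, let $\p\subseteq\p'$ in $\sing R$.
Both primes lie in $\supp R/\p$, and a homeomorphism preserves specialization.
Hence $\gamma_R^{-1}(\p)\subseteq\gamma_R^{-1}(\p')$.
\end{proof}

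The affirmative part of the answer to Matsui's question follows at once.

\begin{cor}\label{mainthm}
Let $\Phi:\ds(R)\to\ds(S)$ be a triangle equivalence.
There is an isomorphism of partially ordered sets $\phi:\sing R\to\sing S$ that restricts to a homeomorphism $\supp M\to\supp\Phi M$ for every $M\in\ds(R)$.
If $\sing R$ is closed, then $\sing S$ is closed and $\phi$ is a homeomorphism.
\end{cor}
\begin{proof}
The equivalence identifies the two centers, and it identifies $\ann_ZM$ with $\ann_Z\Phi M$.
So it identifies $\W(\ds(R))$ with $\W(\ds(S))$.
Put $\phi=\gamma_S\gamma_R^{-1}$ and apply Theorem \ref{thm_global}.
If $\sing R$ is closed, then $\sing R=\supp G$ for some $G$, and hence $\sing S=\phi(\supp G)=\supp\Phi G$.
\end{proof}

The negative part uses a ring constructed by Hochster.

\begin{ex}\label{ex_hochster}
Let $F$ be a field, and let $R$ be the localization of $F[t_i^2,t_i^3\mid i\in\mathbb N]$ at the complement of the union of the primes $(t_i^2,t_i^3)$.
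By \cite[Proposition 1]{Hoc}, this is a noetherian domain whose maximal ideals are the ideals $\m_i=(t_i^2,t_i^3)R$.
The ring $R_{\m_i}$ is the local ring of the cusp over the field $F(t_j\mid j\ne i)$.
These local rings are singular of dimension one, and they are all isomorphic to each other.
Thus $\sing R=\{\m_i\mid i\in\mathbb N\}$ is an infinite set with the cofinite topology, and it is connected.

We claim that localization is a triangle equivalence $\ds(R)\to\bigoplus_{i\in\mathbb N}\ds(R_{\m_i})$.
The support of an object $M$ is closed and misses the generic point.
So it is finite, and $R/\ann_RM$ is artinian.
Hence $\Hom_{\ds(R)}(M,N)$ is the direct sum of its localizations at the $\m_i$, and the functor is fully faithful by Remark \ref{rmk_basic}(3).
A syzygy over $R_{\m_i}$ embeds in a free module with cokernel of finite length.
Therefore every object of $\ds(R_{\m_i})$ is a shift of a module of finite length.
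Such a module is a finitely generated $R$-module supported at $\m_i$, and the claim follows.

A bijection $\mathbb N\sqcup\mathbb N\to\mathbb N$ now gives $\ds(R\times R)\simeq\ds(R)\times\ds(R)\simeq\ds(R)$.
However, $\sing(R\times R)$ is disconnected, so it is not homeomorphic to $\sing R$.
\end{ex}

\section{Residue fields and scheme structure}
To recover more than the topology, we must control the extension $L_R/k$.
We do so by comparing $R$ with a hypersurface, over which the Betti numbers of $k$ are eventually a power of two.

\begin{prop}\label{prop_degree}
Let $R$ be a singular local ring of embedding dimension $\nu$.
Then $[L_R:k]$ divides $2^{\nu-1}$.
In particular, $L_R=k$ unless $k$ is imperfect of characteristic two.
\end{prop}
\begin{proof}
Completion changes neither $E$ nor $\widehat E$.
So we may assume that $R=T/J$, where $(T,\n)$ is a regular local ring of dimension $\nu$ and $0\ne J\subseteq\n^2$.
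Choose $f\in J\setminus\n J$ and put $H=T/(f)$.
Restriction of scalars gives a homomorphism of graded $k$-algebras $\rho:E_R\to E_H$.

We recall why $\rho$ is surjective.
Write $f=\sum_ia_ix_i$, where $\boldsymbol x=x_1,\dots,x_\nu$ generates $\n$.
The minimal free resolution of $k$ over $H$ is the Tate complex
\[
F=H\bigl\langle X_1,\dots,X_\nu,Y\mid\partial X_i=x_i,\ \partial Y=\textstyle\sum_ia_iX_i\bigr\rangle.
\]
Under the isomorphism $\mathrm H_1(\boldsymbol x;R)\cong J/\n J$, the class of $\sum_ia_iX_i$ corresponds to that of $f$, so it is part of a basis.
Hence an acyclic closure $F'$ of $k$ over $R$ is obtained by adjoining further variables to $R\otimes_HF$.
The complex $F'$ is minimal by the theorem of Gulliksen and Schoeller \cite[Theorem 6.3.5]{Avr}.
Thus the natural map $\Tor^H(k,k)\to\Tor^R(k,k)$ is the inclusion $k\otimes_HF\subseteq k\otimes_RF'$, and its $k$-dual $\rho$ is surjective.
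The complex $F$ also shows that $E_H$ has Hilbert series $(1+t)^\nu/(1-t^2)$.
So $\dim_kE_H^i=2^{\nu-1}$ for $i\ge\nu$.

Let $A$ be a finite-dimensional $k$-subalgebra of $C_R$.
By Lemma \ref{lem_torsion}(2) there is an even integer $i=2m\ge\nu$ with $E_R^iA\subseteq E_R^i$.
Choose $w\in E_R^i$ with $\rho(w)=\chi_H^m$.
Let $c\in A$, and let $u\in E_R^i$ satisfy $\rho(u)=0$.
Since $c$ is central in $\widehat E_R$, the equality $w(uc)=(wc)u$ holds in $E_R$.
Applying $\rho$ gives $\chi_H^m\rho(uc)=\rho(wc)\rho(u)=0$, and so $\rho(uc)=0$.
Therefore $E_H^i$ is a quotient $A$-module of $E_R^i$.
The algebra $A$ is local by Proposition \ref{prop_C}, so the degree of its residue field over $k$ divides $\dim_kE_H^i=2^{\nu-1}$.
The field $L_R$ is the directed union of these residue fields, which proves the first assertion.
The second follows because $L_R/k$ is purely inseparable.
\end{proof}

An integral extension of commutative rings is \emph{subintegral} if it is bijective on spectra and induces isomorphisms on all residue fields.
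By Swan \cite[Theorem 4.1]{Swan}, every reduced commutative ring $A$ has a subintegral extension ${}^+\!A$ that is seminormal, and such an extension is unique up to isomorphism over $A$.
It is the \emph{seminormalization} of $A$.
Normal rings are seminormal.

\begin{thm}\label{thm_scheme}
Let $\Phi:\ds(R)\to\ds(S)$ be a triangle equivalence, and let $\phi$ be as in Corollary \ref{mainthm}.
\begin{enumerate}[\rm(1)]
\item
For $\p\in\sing R$, the fields $\kappa(\p)$ and $\kappa(\phi(\p))$ have a common extension that is purely inseparable of degree a power of two over each.
Both extensions are trivial unless $\kappa(\p)$ is imperfect of characteristic two.
\item
Suppose that $\sing R=\V(I)$ and $\sing S=\V(J)$ for radical ideals $I$ and $J$.
Then there are a reduced ring $A$ and universal homeomorphisms
\[
\spec R/I\longleftarrow\spec A\longrightarrow\spec S/J
\]
inducing $\phi$.
If no residue field of $R/I$ is imperfect of characteristic two, then ${}^+(R/I)\cong{}^+(S/J)$.
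\end{enumerate}
\end{thm}
\begin{proof}
We identify the two centers and call them $Z$.

(1) Put $\q=\phi(\p)$, and let $L$ be the residue field of $Z$ at $\gamma_R^{-1}(\p)=\gamma_S^{-1}(\q)$.
By Theorem \ref{thm_global} and Propositions \ref{prop_C} and \ref{prop_degree}, this is a common extension of the required kind.
Both extensions are trivial if the characteristic is not two.
If $\kappa(\p)$ is perfect, then $L=\kappa(\p)$.
A field with a perfect finite extension is perfect, so in this case $L=\kappa(\q)$ as well.

(2) Choose $G$ with $\supp G=\sing R$, and put $A=Z/\sqrt{\ann_ZG}$.
We have $I=\sqrt{\ann_RG}$ and $J=\sqrt{\ann_S\Phi G}$.
By Remark \ref{rmk_basic}(2), the ring $A$ is an integral extension of both $R/I$ and $S/J$.
These extensions are bijective on spectra by Theorem \ref{thm_global}, and purely inseparable on residue fields by the proof of (1).
Hence they give universal homeomorphisms.
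Under the last hypothesis they are subintegral, and so ${}^+(R/I)\cong{}^+\!A\cong{}^+(S/J)$.
\end{proof}

Every affine noetherian scheme is, up to nilpotents, a singular locus.
This gives a reconstruction theorem for rings; compare \cite[Corollary 4.10]{M2019}, which concerns Gorenstein isolated singularities.

\begin{cor}\label{cor_rings}
Let $A$ and $B$ be commutative noetherian rings, and let $r,s\ge2$.
Suppose that $A[x]/(x^r)$ and $B[x]/(x^s)$ are singularly equivalent.
Then $\spec A$ and $\spec B$ are homeomorphic.
If $A$ and $B$ are seminormal and $2$ is a unit of $A$, then $A\cong B$.
\end{cor}
\begin{proof}
No localization of $A[x]/(x^r)$ at a prime is reduced.
So the singular locus of this ring is its whole spectrum, and its reduced coordinate ring is $A_{\mathrm{red}}$.
The same holds for $B$.
Now use Corollary \ref{mainthm} and Theorem \ref{thm_scheme}(2).
\end{proof}

The inseparable extensions allowed above do occur.

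\begin{ex}\label{ex_two}
Let $k$ be a field of characteristic two, let $a\in k$ be a nonsquare, and put $L=k(\sqrt a)$.
Consider
\[
R=k+tL[[t]]\cong k[[x,y]]/(x^2+ay^2),\qquad S=L[x]/(x^2).
\]
Both rings are Gorenstein, so their singularity categories are the stable categories of maximal Cohen--Macaulay modules \cite{Buc}.
Put $V=L[[t]]$, so that $\m=tV$.
If $N$ is a maximal Cohen--Macaulay $R$-module without free summands, then $N^*=\Hom_R(N,\m)$ is a $V$-module.
Hence so is $N\cong N^{**}$, and $N$ is free over $V$.
Moreover, $\underline{\End}_R(V)=V/(R:V)=L$.
Thus $\ds(R)$ is $k$-linearly equivalent to $\mod L$, and so is $\ds(S)$.
The field $L$ has no nontrivial $k$-automorphism, so both shift functors are isomorphic to the identity.
In a semisimple triangulated category the exact triangles are the split ones.
We obtain a $k$-linear triangle equivalence $\ds(R)\simeq\ds(S)$.
In particular, the residue field of $Z(\ds(R))$ is $L$, whereas that of $R$ is $k$.
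\end{ex}

\begin{rem}
We do not know whether $R/I\cong S/J$ in Theorem \ref{thm_scheme}(2) when $2$ is a unit and these rings are not seminormal.
\end{rem}

\section{Further applications}
Corollary \ref{mainthm} shows that singular equivalences respect supports, and this allows us to localize them.
Following Takahashi \cite{T2023}, a local ring $R$ is \emph{dominant} if every nonzero thick subcategory of $\ds(R)$ contains $k$.
Cases of part (2) below are known for isolated singularities \cite[Section 2]{Kal2}, and for local rings that are both assumed to be Gorenstein; see \cite{Put}.
The comparison of lengths over a central ring in its proof is also used in \cite{Put}.

\begin{thm}\label{thm_loci}
Let $\Phi$ and $\phi$ be as in Corollary \ref{mainthm}.
Let $\p\in\sing R$ and $\q=\phi(\p)$.
\begin{enumerate}[\rm(1)]
\item
The functor $\Phi$ induces a triangle equivalence $\ds(R_\p)\simeq\ds(S_\q)$.
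\item
The ring $R_\p$ is Gorenstein, a complete intersection of codimension $c$, or dominant if and only if $S_\q$ has the same property.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\mathcal S(\p)$ be the thick subcategory of objects $M\in\ds(R)$ with $\p\notin\supp M$, that is, with $\ann_RM\not\subseteq\p$.
By \cite[Lemma 3.1]{M2021}, which holds for every $R$-linear triangulated category, the morphism modules of $\ds(R)/\mathcal S(\p)$ are the localizations at $\p$ of those of $\ds(R)$.
Hence $\ds(R)/\mathcal S(\p)\simeq\ds(R_\p)$ by Remark \ref{rmk_basic}(3) and (5).
The same holds for $S$ and $\q$, and $\Phi$ carries $\mathcal S(\p)$ onto $\mathcal S(\q)$ by Corollary \ref{mainthm}.

(2) By (1) we may assume that $R$ and $S$ are singular local rings, with residue fields $k$ and $l$.
The objects of $\ds(R)$ supported in $\{\m\}$ are exactly those of $\thick k$.
Indeed, if $\ann_RM$ is $\m$-primary and $K$ is the Koszul complex on a generating set of it, then $M$ is a direct summand in $\ds(R)$ of $K\otimes_RM$, whose homology has finite length.
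An order isomorphism $\sing R\to\sing S$ matches the maximal ideals, so $\Phi(\thick k)=\thick l$.
This settles dominance.

Let $Z$ be the common center and $L$ its residue field.
By Theorem \ref{thm_local} and Proposition \ref{prop_degree}, every $Z$-module $N$ satisfies
\[
\ell_R(N)=[L:k]\,\ell_Z(N),\qquad\ell_S(N)=[L:l]\,\ell_Z(N),
\]
and both degrees are finite.
By Avramov and Veliche \cite[Theorem 6.4]{AV}, the ring $R$ is Gorenstein if and only if $\widehat E^i$ is finite-dimensional for all $i$.
This holds if and only if all morphism modules in $\thick k$ have finite length over $Z$, a condition that $\Phi$ preserves.

Suppose finally that both rings are Gorenstein.
Then $\widehat E^i=E^i$ for $i\gg0$.
So the complexity of $k$ is the infimum of the integers $c\ge0$ such that $\ell_Z\Hom_{\ds(R)}(M,N[i])=O(i^{c-1})$ as $i\to\infty$ for all $M,N\in\thick k$.
Hence $k$ and $l$ have the same complexity.
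By Gulliksen's theorem, the complexity of the residue field is finite precisely for complete intersections, and then it equals the codimension; see \cite{Gul} and \cite[Section 8.1]{Avr}.
\end{proof}

A decomposition of a triangulated category as a product gives an idempotent of its center.
Our results rule this out whenever the singular locus is closed and connected.

\begin{cor}\label{cor_connected}
Suppose that $R$ is local, or that $\sing R$ is closed and connected.
Then $\ds(R)$ is not a product of two nonzero triangulated categories.
\end{cor}
\begin{proof}
We may assume that $\ds(R)\ne0$.
The local case follows from Theorem \ref{thm_local}.
In the other case, $\W(\ds(R))$ is connected by Theorem \ref{thm_global}.
A nonzero idempotent $e$ of the center $Z$ is nonzero, and hence not nilpotent, in some $Z/\ann_ZM$.
So it lies outside some prime in $\W(\ds(R))$.
If both $e$ and $1-e$ were nonzero, they would therefore disconnect this space.
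\end{proof}

\begin{rem}
Many singular equivalences hold only after idempotent completion.
Natural transformations extend uniquely to the idempotent completion, and the annihilator of an object is contained in that of each direct summand.
So idempotent completion changes neither $Z(\T)$ nor $\W(\T)$, nor the property that $\W(\T)=\V(\ann_ZG)$ for a single object $G$.
Consequently, Theorem \ref{int_thm1}(1), (2) and Theorem \ref{thm_scheme} remain valid if only the idempotent completions of $\ds(R)$ and $\ds(S)$ are triangle equivalent.
\end{rem}

\end{document}
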